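\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\FFbar}{\overline{\FF}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
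\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ab}{\mathrm{ab}}

\title[Ihara's Lemma via CM points]{Ihara's Lemma for Shimura curves over totally real fields via CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We give a short proof of Ihara's Lemma for Shimura curves over totally real fields.  It applies to every prime $l$
  and every non-Eisenstein maximal ideal, and so recovers the theorem of Manning and Shotton without their hypotheses
  on the image of the Galois representation.  A class killed by the degeneracy map is determined by its monodromy
  around closed chains of CM points.  Shimura's reciprocity law then forces the Galois action on such classes to be
  abelian.
\end{abstract}
\maketitle

\section{Introduction}

Let $N$ be a positive integer, and let $p \nmid N$ and $l$ be primes.  The modular curve $X_0(Np)$ maps to $X_0(N)$ in
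two ways, by remembering the source or the target of a $p$-isogeny.  Adding the two pullbacks gives
\[\pi^* : H^1(X_0(N), \FF_l)^2 \to H^1(X_0(Np), \FF_l).\]
The following statement goes back to \cite{Iha75} Lemma~3.2, and is the main input to Ribet's level raising theorem
\cite{Rib84}.

\begin{theorem*}[Ihara's Lemma]
  The kernel of $\pi^*$ is supported on Eisenstein maximal ideals of the Hecke algebra.
\end{theorem*}

Now let $F$ be a totally real field and $D$ a quaternion division algebra over $F$ that splits at exactly one infinite
place.  Let $X_K$ be the Shimura curve of a sufficiently small level $K$, and let $\pf$ be a finite place at which $D$
and $K$ are unramified.  There are again two degeneracy maps $\pi_1, \pi_2 : X_{K_0(\pf)} \to X_K$.  We prove:

\begin{theorem}\label{thm:intro}
  For every prime $l$ and every non-Eisenstein maximal ideal $\mf$ of the Hecke algebra, the map
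  \[\pi^* = \pi_1^* + \pi_2^* : H^1(X_K, \FF_l)_\mf^2 \to H^1(X_{K_0(\pf)}, \FF_l)_\mf\]
  is injective.
\end{theorem}

The place $\pf$ may divide $l$, and $D$ and $K$ may ramify above $l$.  Theorem~\ref{thm:main} below includes the
versions for local systems and for homology.

The classical proof uses the congruence subgroup property of $SL_2(\ZZ[1/p])$.  Its quaternionic analogue is an open
case of Serre's conjecture on congruence subgroups (see the introduction to \cite{Rap26}), and earlier work avoids it
in two ways.
\begin{itemize}
\item Diamond and Taylor \cite{DT94} treat $F = \QQ$ by crystalline methods.  They need good reduction at $l$ and a
  bound on the weight in terms of $l$.
\item Manning and Shotton \cite{MS21} treat every $F$, with no local conditions at $l$.  They assume that $l > 2$, that
  the image of the Galois representation $\rhobar_\mf$ contains a conjugate of $SL_2(\FF_l)$, and a further condition
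  when $l = 5$.  They reduce to a definite quaternion algebra by patching the vanishing cycle filtration at an
  auxiliary prime and computing the local deformation rings there.
\end{itemize}

Our argument uses no patching, deformation theory or bad reduction, and no second quaternion algebra.  Its content is
the following statement, in which Hecke operators do not appear.

\begin{theorem}\label{thm:abelian}
  For every finite abelian group $A$, the absolute Galois group of $F$ acts through an abelian quotient on the kernel
  of \[\pi^* : H^1(X_K, A)^2 \to H^1(X_{K_0(\pf)}, A).\]
\end{theorem}

Theorem~\ref{thm:intro} follows from this by the Eichler--Shimura relation.  To prove Theorem~\ref{thm:abelian} we
begin as in the classical case: an element $w$ of the kernel gives a homomorphism $f_w : \Gamma \to A$, where $\Gamma$
is a $\pf$-arithmetic subgroup of $D^\times$.  We do not try to show that $f_w$ kills a congruence subgroup.  Instead
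we use the fact that $\Gamma$ is dense in $PSL_2(\RR)$, so that $f_w$ is determined by its values on \emph{elliptic}
elements.  An elliptic element $\gamma$ generates a CM extension $E/F$, and its fixed point gives a closed chain of CM
points linked by the Hecke correspondence at $\pf$.  The value $f_w(\gamma)$ is the monodromy of $w$ around this chain,
which is an algebraic notion.  As the chain is defined over $E^{\ab}$, the value does not change when $w$ is moved by
$\Gal(\Fbar/E^{\ab})$.  There is enough freedom in the choice of $E$ to conclude.

Several parts of this are borrowed.  The passage from $w$ to $f_w$ by an amalgamated product is the method of Ihara and
Ribet \cite{Iha75, Rib84}; for quaternion algebras over $\QQ$ it is written out in \cite{CT08} section~3.  The link
between elliptic elements of $\Gamma$ and CM points is basic to Ihara's work \cite{Iha08}, and for modular curves our
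chains are cycles in the isogeny graphs studied by Kohel \cite{Koh96}.  Coverings compatible with a correspondence
occur in \cite{Iha75}, and line bundles compatible with one in \cite{Kri18}.  The final use of the Eichler--Shimura
relation follows Mazur, \cite{Maz77} section~II.14.  The step that we believe to be new is the use of these chains to
control the Galois action on the kernel.

\subsection{Applications}

The group $H^1(X_K, \ZZ_l)$ is finite free over $\ZZ_l$, with reduction $H^1(X_K, \FF_l)$.  So Theorem~\ref{thm:intro}
implies that
\[\pi^* : H^1(X_K, \ZZ_l)_\mf^2 \to H^1(X_{K_0(\pf)}, \ZZ_l)_\mf\]
is injective with torsion-free cokernel.  For the uses of Ihara's Lemma in level raising, freeness over Hecke algebras
and Iwasawa theory, see \cite{MS21} section~1.1.

\subsection{Outline of the paper}

Section~\ref{sec:shimura} fixes notation and states the classical facts about Shimura curves that we quote.
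Section~\ref{sec:groups} proves two lemmas about $\Gamma$.  Section~\ref{sec:monodromy} contains the monodromy
calculation, and section~\ref{sec:ihara} deduces the theorems.

\subsection{Notation}

Let $\tau$ be the infinite place at which $D$ splits.  We regard $F$ as a subfield of $\RR$ by $\tau$, and let $\Fbar$
be its algebraic closure in $\CC$.  For a number field $E \subset \Fbar$ we put $G_E = \Gal(\Fbar/E)$, and $E^{\ab}$ is
its maximal abelian extension.  A finite place $v$ of $F$ has local ring of integers $\Oc_v \subset F_v$, uniformizer
$\varpi_v$, residue field $k_v$ of order $\Nm(v)$, and geometric Frobenius $\Frob_v$.  The adeles and finite adeles of
$F$ are $\AA$ and $\AA_f$, and a superscript $v$ omits the factor at $v$.  The cohomology of a curve over $F$ means the
\'etale cohomology of its base change to $\Fbar$, which we identify with the singular cohomology of its complex points.

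\section{Shimura curves}\label{sec:shimura}

\subsection{}
Let $G$ be the algebraic group $D^\times$ over $F$, let $\nu$ be the reduced norm, and let $G'$ be its kernel.  Fix a
maximal order of $D$.  At each place $v$ where $D$ splits, identify $D \otimes_F F_v$ with $M_2(F_v)$, in such a way
that for finite $v$ the completed order is $M_2(\Oc_v)$.  The group $G(F)^+ = \{\gamma \in G(F): \nu(\gamma) > 0\}$
acts on the upper half plane $\Hc$ through $G(F_\tau) = GL_2(\RR)$.

For a compact open subgroup $K \subset G(\AA_f)$ and $g \in G(\AA_f)$, put
\[\Gamma_{g,K} = G(F)^+ \cap gKg^{-1}.\]
As in \cite{MS21}, we always take $K$ to be \emph{sufficiently small}: no non-scalar element of any $\Gamma_{g,K}$ has
a fixed point in $\Hc$.  We call $K$ \emph{unramified} at a finite place $v$ if $D$ splits at $v$ and
$K = K^v \times GL_2(\Oc_v)$ with $K^v \subset G(\AA_f^v)$.  This holds for almost all $v$.

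The Shimura curve $X_K$ is the canonical model over $F$ of
\[X_K(\CC) = G(F)^+ \backslash \left(G(\AA_f)/K \times \Hc\right).\]
It is smooth and projective.  For each $g$, the map $z \mapsto [g,z]$ identifies $\Gamma_{g,K}\backslash\Hc$ with a
connected component of $X_K(\CC)$.

\subsection{}
Suppose that $K$ is unramified at $\pf$.  Put $\omega = \diag(\varpi_\pf, 1) \in GL_2(F_\pf)$ and
$K_0(\pf) = K \cap \omega^{-1}K\omega$.  The degeneracy maps $X_{K_0(\pf)} \to X_K$ are
\[\pi_1[g,z] = [g,z], \qquad \pi_2[g,z] = [g\omega^{-1}, z].\]
Both are defined over $F$.

\subsection{}
Call $\gamma \in G(F)^+$ \emph{elliptic} if its reduced characteristic polynomial has no root in $\RR$.  It then has a
unique fixed point in $\Hc$, and the roots generate a quadratic extension $E_\gamma \subset \Fbar$ of $F$.  We need
only the following part of the reciprocity law that defines the canonical model.

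\begin{theorem}[Shimura \cite{Shi70}; see \cite{Del79} section~2.2]\label{thm:CM}
  If $z \in \Hc$ is the fixed point of an elliptic element $\gamma$, then $[g,z] \in X_K(E_\gamma^{\ab})$ for all $K$
  and all $g \in G(\AA_f)$.
\end{theorem}

\subsection{}\label{sec:hecke}
Let $l$ be a prime.  Let $S$ be a finite set of places that contains $\pf$ and the places above $l$ and $\infty$, and
outside which $K$ is unramified.  The polynomial ring $\TT = \ZZ_l[T_v, S_v : v \notin S]$ acts on the cohomology of
$X_K$ and $X_{K_0(\pf)}$, with $T_v$ and $S_v$ given by the double cosets of $\diag(\varpi_v, 1)$ and
$\diag(\varpi_v,\varpi_v)$.  This action commutes with $G_F$ and with $\pi_1^*$ and $\pi_2^*$.

\begin{theorem}[Eichler--Shimura relation; \cite{Shi70}, \cite{Car86} section~10.3]\label{thm:ES}
  For almost all $v$, the $G_F$-module $H^1(X_K, \FF_l)$ is unramified at $v$ and is killed by
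  \[\Frob_v^2 - T_v \Frob_v + \Nm(v)S_v.\]
\end{theorem}

Let $\mf$ be a maximal ideal of $\TT$ with finite residue field, and fix an embedding $\TT/\mf \subset \FFbar_l$.  We
call $\mf$ \emph{non-Eisenstein} if there is a continuous irreducible representation
$\rhobar_\mf : G_F \to GL_2(\FFbar_l)$ such that, for almost all $v$, the characteristic polynomial of
$\rhobar_\mf(\Frob_v)$ is\footnote{Other sign conventions, for Frobenius elements, the canonical model or the Hecke
  action, replace $\rhobar_\mf$ by a twist of itself or of its dual.  This has no effect on what follows.}
\[Q_v(X) = X^2 - T_vX + \Nm(v)S_v \pmod{\mf}.\]

\begin{lemma}\label{lem:character}
  If $\mf$ is non-Eisenstein, then there is no continuous character $\chi : G_F \to \FFbar_l^\times$ with
  $Q_v(\chi(\Frob_v)) = 0$ for almost all $v$.
\end{lemma}
\begin{proof}
  Given such a $\chi$, the representations $\rhobar_\mf$ and $\chi \oplus \chi^{-1}\det\rhobar_\mf$ have the same
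  characteristic polynomials at almost all $\Frob_v$.  By the Chebotarev and Brauer--Nesbitt theorems they are
  isomorphic, which contradicts irreducibility.
\end{proof}

\section{Group theory lemmas}\label{sec:groups}

In this section and the next, $K$ is unramified at $\pf$ and $g \in G(\AA_f)$ is fixed.  Put
\[\Gamma_1 = \Gamma_{g,K}, \qquad \Gamma_2 = \Gamma_{g\omega^{-1},K}, \qquad
  \Gamma_0 = \Gamma_1 \cap \Gamma_2 = \Gamma_{g,K_0(\pf)}.\]
These are subgroups of
\[\Gamma = G(F)^+ \cap g\left(K^\pf \times \{x \in GL_2(F_\pf) : \det x \in \Oc_\pf^\times\}\right)g^{-1}.\]
Let $\Gamma' = \Gamma \cap G'(F)$.  The strong approximation theorem (\cite{PR94} Theorem~7.12) says that $G'(F)$ is
dense in $G'(\AA^v)$ whenever $D$ splits at $v$.  We use it once with $v = \tau$ and once with $v = \pf$.  The first
lemma is well known (see \cite{Ser80} section~II.1.4).

\begin{lemma}\label{lem:amalgam}
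  We have $\Gamma = \Gamma_1 *_{\Gamma_0} \Gamma_2$.
\end{lemma}
\begin{proof}
  Let $\Gamma$ act on the Bruhat--Tits tree of $GL_2(F_\pf)$ through $\gamma \mapsto g_\pf^{-1}\gamma g_\pf$.  Since
  the determinants are units, it preserves each of the two types of vertex, and the stabilizers of the adjacent
  vertices $[\Oc_\pf^2]$ and $[\omega^{-1}\Oc_\pf^2]$ are $\Gamma_1$ and $\Gamma_2$.  By strong approximation with
  $v = \tau$, the group $\Gamma'$ is dense in $SL_2(F_\pf)$, and so is transitive on edges.  An edge is therefore a
  fundamental domain for $\Gamma$.  A group acting on a tree with an edge as fundamental domain is the amalgam of the
  two vertex stabilizers along their intersection (\cite{Ser80} section~I.4.1, Theorem~6).
\end{proof}

\begin{lemma}\label{lem:elliptic}
  Let $\qf \neq \pf$ be a finite place at which $K$ is unramified, with $\Nm(\qf) > 3$.  Then every coset of
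  $[\Gamma, \Gamma]$ in $\Gamma$ contains an elliptic element $\gamma$ such that $\qf$ is inert in $E_\gamma$.
\end{lemma}
\begin{proof}
  Map $\Gamma$ to $GL_2(\RR) \times GL_2(k_\qf)$ by
  $\gamma \mapsto (\gamma,\ g_\qf^{-1}\gamma g_\qf \bmod \qf)$.  By strong approximation with $v = \pf$, the group
  $\Gamma'$ is dense in the open subgroup
  \[G'(F \otimes_\QQ \RR) \times \left(G'(\AA_f^\pf) \cap gK^\pf g^{-1}\right)\]
  of $G'(\AA^\pf)$.  It therefore has dense image in $SL_2(\RR) \times SL_2(k_\qf)$.  This last group is perfect, as
  $\Nm(\qf) > 3$, so $[\Gamma',\Gamma']$ also has dense image in it.

  Let $\gamma_0 \in \Gamma$ and $d = \nu(\gamma_0)$, a positive number that is a unit at $\qf$.  The image of
  $\gamma_0[\Gamma',\Gamma']$ is then dense in the set of pairs of matrices with determinants $(d, d \bmod \qf)$.  In
  this set, the pairs whose characteristic polynomials are both irreducible form an open subset.  It is nonempty: over
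  $\RR$ the polynomial $X^2 + d$ is irreducible, and over $k_\qf$ the polynomial $X^2 - tX + d$ is reducible only if
  $t = a + d/a$ for some $a \in k_\qf^\times$, which excludes at most $\Nm(\qf) - 1$ values of $t$.  Any
  $\gamma \in \gamma_0[\Gamma',\Gamma']$ that maps into this subset has the required properties.
\end{proof}

\section{Monodromy}\label{sec:monodromy}

\subsection{}\label{sec:torsors}
Let $A$ be a finite abelian group.  A class $c \in H^1(X_K, A)$ is the isomorphism class of an \'etale $A$-torsor $P$
over $X_{K,\Fbar}$; we write the action of $A$ on $P$ additively.  Let $h \in G(\AA_f)$.  As $\Hc$ is simply connected,
the map $z \mapsto [h,z]$ has a continuous lift $s : \Hc \to P(\CC)$, unique up to adding a constant.  The formula
\begin{equation}\label{eq:monodromy}
  s(z) = s(\gamma z) + f(\gamma) \qquad (\gamma \in \Gamma_{h,K},\ z \in \Hc)
\end{equation}
defines a homomorphism $f : \Gamma_{h,K} \to A$, the \emph{monodromy} of $c$, which does not depend on the choice of
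$P$ or $s$.  This is the usual injection $H^1(\Gamma_{h,K}\backslash\Hc, A) \to \Hom(\Gamma_{h,K}, A)$.  In particular,
$c$ is determined by its monodromies for all $h$.

\subsection{}
Changing the sign of the second coordinate identifies the kernel of $\pi^*$ with
\[W = \{(c_1, c_2) \in H^1(X_K, A)^2 : \pi_1^*c_1 = \pi_2^*c_2\}.\]
We say that a triple $(P_1, P_2, \theta)$ \emph{represents} $w = (c_1,c_2) \in W$ if $P_i$ is a torsor with class $c_i$
and $\theta : \pi_1^*P_1 \to \pi_2^*P_2$ is an isomorphism of torsors over $X_{K_0(\pf), \Fbar}$.  Each point
$y \in X_{K_0(\pf)}(\CC)$ then gives an $A$-equivariant bijection of fibres
\[\theta_y : P_{1,\pi_1(y)} \to P_{2,\pi_2(y)}.\]

Given such a triple, choose a continuous lift $s_1 : \Hc \to P_1(\CC)$ of $z \mapsto [g,z]$, and put
\begin{equation}\label{eq:sections}
  s_2(z) = \theta_{[g,z]}(s_1(z)).
\end{equation}
Then $s_2 : \Hc \to P_2(\CC)$ is a continuous lift of $z \mapsto [g\omega^{-1},z]$.  So $s_i$ computes the monodromy
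$f_i : \Gamma_i \to A$ of $c_i$, for $i = 1, 2$.  If $\gamma \in \Gamma_0$ then $[g,\gamma z] = [g,z]$ in
$X_{K_0(\pf)}(\CC)$, and \eqref{eq:monodromy} and \eqref{eq:sections} give $f_1(\gamma) = f_2(\gamma)$.  By
Lemma~\ref{lem:amalgam} there is a unique homomorphism
\[f_w : \Gamma \to A\]
extending $f_1$ and $f_2$.  Like $f_1$ and $f_2$, it depends only on $w$ and $g$, and not on the triple.

\subsection{}
The next proposition is the key step.

\begin{proposition}\label{prop:key}
  Let $\gamma \in \Gamma$ be elliptic, and let $\sigma \in G_F$ act trivially on $E_\gamma^{\ab}$.  Then
  $f_{\sigma w}(\gamma) = f_w(\gamma)$ for all $w \in W$.
\end{proposition}

\begin{proof}
  We first attach a closed chain of points to $\gamma$.  By Lemma~\ref{lem:amalgam} we may write
  $\gamma = \gamma_{2n}\cdots\gamma_2\gamma_1$, with $\gamma_j \in \Gamma_2$ for $j$ odd and $\gamma_j \in \Gamma_1$
  for $j$ even.  Let $z_1 \in \Hc$ be the fixed point of $\gamma$, and put
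  \[z_{j+1} = \gamma_jz_j, \qquad y_j = [g,z_j] \in X_{K_0(\pf)}(\CC).\]
  Then $z_{2n+1} = z_1$, so $y_{2n+1} = y_1$, and
  \[\pi_2(y_j) = \pi_2(y_{j+1}) \text{ for $j$ odd}, \qquad \pi_1(y_j) = \pi_1(y_{j+1}) \text{ for $j$ even}.\]
  Since $y_j = [(\gamma_{j-1}\cdots\gamma_1)^{-1}g, z_1]$, Theorem~\ref{thm:CM} shows that every $y_j$ is defined over
  $E_\gamma^{\ab}$.  Thus $\sigma(y_j) = y_j$.

  Next we express $f_w(\gamma)$ in terms of this chain.  Let $(P_1,P_2,\theta)$ be any triple representing $w$.  The
  composite
  \[\Theta = (\theta_{y_{2n}}^{-1}\theta_{y_{2n-1}}) \circ \cdots \circ (\theta_{y_2}^{-1}\theta_{y_1})\]
  is an $A$-equivariant permutation of the fibre $P_{1,\pi_1(y_1)}$.  For $j$ odd, \eqref{eq:monodromy} and
  \eqref{eq:sections} give
  \begin{align*}
    \theta_{y_{j+1}}^{-1}\theta_{y_j}\bigl(s_1(z_j)\bigr)
    &= \theta_{y_{j+1}}^{-1}\bigl(s_2(z_{j+1}) + f_w(\gamma_j)\bigr) \\
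    &= s_1(z_{j+1}) + f_w(\gamma_j) \\
    &= s_1(z_{j+2}) + f_w(\gamma_{j+1}) + f_w(\gamma_j).
  \end{align*}
  Applying this for $j = 1, 3, \ldots, 2n-1$, and using $z_{2n+1} = z_1$, we find that
  \begin{equation}\label{eq:translation}
    \Theta \text{ is translation by } f_w(\gamma).
  \end{equation}

  Finally we apply $\sigma$.  The curves and the maps $\pi_i$ are defined over $F$, so the conjugate triple
  $({}^\sigma P_1, {}^\sigma P_2, {}^\sigma\theta)$ represents $\sigma w$.  Let $\Theta'$ be the permutation formed from
  this triple and the same chain $(y_j)$.  All the fibres involved consist of $\Fbar$-points.  The bijections
  $\sigma : P_i(\Fbar) \to {}^\sigma P_i(\Fbar)$ are $A$-equivariant, and they satisfy
  \[({}^\sigma\theta)_{\sigma(y)} \circ \sigma = \sigma \circ \theta_y \qquad (y \in X_{K_0(\pf)}(\Fbar)).\]
  As $\sigma(y_j) = y_j$ for all $j$, we get $\Theta' = \sigma\Theta\sigma^{-1}$, which is translation by
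  $f_w(\gamma)$.  But \eqref{eq:translation}, applied to the conjugate triple, says that $\Theta'$ is translation by
  $f_{\sigma w}(\gamma)$.
\end{proof}

\section{Ihara's lemma}\label{sec:ihara}

\subsection{Statements}

Let $K$ be sufficiently small and unramified at $\pf$, let $l$ be any prime, and let $S$ and $\TT$ be as in
section~\ref{sec:hecke}.  Let $V$ be a finite-dimensional continuous $\FF_l$-representation of $K^\pf$, inflated to
$K$.  In order that $V$ define a local system $\Lambda$ on $X_K$ and $X_{K_0(\pf)}$, with an action of $\TT$ on its
cohomology, we require as usual that $K \cap F^\times$ and the groups $GL_2(\Oc_v)$ for $v \notin S$ act trivially on
$V$.  We let $\TT$ act on homology by duality.  The following contains \cite{MS21} Theorems~1.1 and~6.5.

\begin{theorem}\label{thm:main}
  Let $\mf$ be a non-Eisenstein maximal ideal of $\TT$.  Then:
  \begin{enumerate}
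  \item $\pi^* : H^1(X_K,\FF_l)_\mf^2 \to H^1(X_{K_0(\pf)},\FF_l)_\mf$ is injective;
  \item $(\pi_{1,*},\pi_{2,*}) : H_1(X_{K_0(\pf)},\FF_l)_\mf \to H_1(X_K,\FF_l)_\mf^2$ is surjective;
  \item $\pi^* : H^1(X_K,\Lambda)_\mf^2 \to H^1(X_{K_0(\pf)},\Lambda)_\mf$ is injective.
  \end{enumerate}
\end{theorem}

\subsection{The auxiliary prime}

Let $A$ and $W$ be as in section~\ref{sec:monodromy}.  As $W$ is finite, $G_F$ acts on it through $\Gal(L/F)$ for some
finite Galois extension $L/F$.  Infinitely many places split completely in $L$.  Choose one, $\qf \neq \pf$, such that
$K$ is unramified at $\qf$ and $\Nm(\qf) > 3$.

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
  Let $w \in W$, and let $\sigma_0$ lie in the commutator subgroup of $\Gal(L/F)$.  We must show that
  $\sigma_0 w = w$.

  Fix $g \in G(\AA_f)$, and let $\gamma \in \Gamma$ be an elliptic element such that $\qf$ is inert in $E = E_\gamma$.
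  Then $E \not\subset L$, so $G_E$ surjects onto $\Gal(L/F)$.  Hence $\sigma_0$ lifts to some $\sigma \in [G_E,G_E]$.
  This $\sigma$ acts trivially on $E^{\ab}$, and Proposition~\ref{prop:key} gives
  $f_{\sigma_0 w}(\gamma) = f_w(\gamma)$.  By Lemma~\ref{lem:elliptic} such elements $\gamma$ represent every class in
  $\Gamma/[\Gamma,\Gamma]$, so $f_{\sigma_0 w} = f_w$.

  Write $w = (c_1,c_2)$.  Restricting to $\Gamma_1$ and $\Gamma_2$ and letting $g$ vary, we see that $\sigma_0c_i$ and
  $c_i$ have the same monodromy on $\Gamma_{h,K}$ for every $h$.  By section~\ref{sec:torsors}, they are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Take $A = \FF_l$, and suppose that $W_\mf \neq 0$.  Then $W[\mf] \otimes_{\TT/\mf} \FFbar_l$ is a nonzero
  finite-dimensional representation of $G_F$.  Its image is abelian by Theorem~\ref{thm:abelian}, so it contains a line
  on which $G_F$ acts by a character $\chi$.  By Theorem~\ref{thm:ES} we have $Q_v(\chi(\Frob_v)) = 0$ for almost all
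  $v$, contradicting Lemma~\ref{lem:character}.  This proves (1), and (2) is its dual.

  Part (3) follows by a standard change of level, also used in \cite{MS21} section~6.1, which we recall.  Let $H$ be
  the kernel of $K \to GL(V)$.  It is unramified at $\pf$ and outside $S$, and $X_H \to X_K$ is an \'etale
  $K/H$-torsor on which $\Lambda$ becomes constant.  The Hochschild--Serre spectral sequence gives an exact sequence of
  $\TT$-modules
  \begin{equation}\label{eq:HS}
    0 \to H^1\bigl(K/H, H^0(X_H,\FF_l) \otimes V\bigr) \to H^1(X_K,\Lambda) \to H^1(X_H,\FF_l) \otimes V.
  \end{equation}
  The reduced norm identifies the set of components of $X_H(\CC)$ with the finite abelian group
  $C = \AA_f^\times/F^{\times}_+\nu(H)$, where $F^\times_+$ is the group of totally positive elements (\cite{Car86}
  section~1.2).  On $H^0(X_H,\FF_l)$ we then have $T_v = (1 + \Nm(v))[\varpi_v]$ and $S_v = [\varpi_v]^2$, where
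  $[\varpi_v]$ is translation on $C$.  If $H^0(X_H,\FF_l)[\mf] \otimes_{\TT/\mf} \FFbar_l$ were nonzero, it would
  contain a character $\psi$ of $C$, and we would have $Q_v(\psi(\varpi_v)) = 0$ for all $v \notin S$.  By class field
  theory this contradicts Lemma~\ref{lem:character}.

  So the first term of \eqref{eq:HS} vanishes after localizing at $\mf$, and the last map becomes injective.  That map
  is pullback to level $H$, which commutes with $\pi_1^*$ and $\pi_2^*$.  Thus (3) for $K$ follows from (1) for $H$.
\end{proof}

\end{document}
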